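\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[a4paper,width=16.2cm,top=3cm,bottom=3cm]{geometry}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\fol}{\mathscr{F}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}

\title{Exceptional minimal sets with a simply connected leaf}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\fol$ be a singular holomorphic foliation on a complex surface and $\Lambda$ be an exceptional minimal set without transverse invariant measure. Suppose that one leaf of $\Lambda$ is simply connected. We show that either $\fol$ is transversely projective near $\Lambda$, or $\Lambda$ is a real analytic Levi-flat hypersurface with non-discrete holonomy. No expansion is assumed. On a projective surface, it follows that either $\Lambda$ is a Levi-flat hypersurface, or $\fol$ is a rational pull-back of a Riccati foliation.
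\end{abstract}

\maketitle

\section{Introduction}

Harmonic measures describe where the leaves of a holomorphic foliation go. They now come with ergodic theorems, Lyapunov exponents and several notions of entropy, see for instance~\cite{DK,DNS,Bac}. One of the problems behind this theory is to understand the leaves that stay away from the singularities. It was raised for $\mathbb{P}^2$ by Camacho, Lins~Neto and Sad~\cite{CLS}, and we refer to~\cite{CR} for recent work. On other projective surfaces, such leaves do exist. The suspension of a representation of a surface group onto a Kleinian group is a Riccati foliation on a ruled surface, in which the limit set sweeps out a compact lamination. As far as we know, all the examples on projective surfaces that carry no transverse invariant measure are transversely projective. One would like to know whether this is forced. Here, we treat laminations which contain a simply connected leaf. This is the topology that Anosov's conjecture predicts for the typical leaf of a typical foliation.

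We first fix some terminology. Let $\fol$ be a holomorphic foliation on a complex surface $M$, with singular set $E$. An \emph{exceptional minimal set} is a non-empty compact union of leaves $\Lambda\subset M\setminus E$, in which every leaf is dense, which has empty interior and is not a compact leaf. We allow $\Lambda$ to be a real hypersurface, which is then Levi-flat. We say that $\fol$ is \emph{transversely projective near $\Lambda$} if a neighbourhood of $\Lambda$ is covered by submersive first integrals that differ by M\"obius transformations. A \emph{holonomy map} is an injective holomorphic map between domains of transversals, all the germs of which are holonomies of leafwise paths. The holonomy of $\Lambda$ is \emph{discrete} if, on a transverse disk meeting $\Lambda$, the identity is never a uniform limit of other holonomy maps. Finally, $\Lambda$ has \emph{hyperbolic holonomy} if the holonomy of some loop in a leaf of $\Lambda$ has a derivative of modulus different from~$1$. Ergodic theory enters through the following result.

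\begin{thm}[Deroin--Kleptsyn~{\cite[Theorem~B and Corollary~1.3]{DK}}]\label{thmDK}
Suppose that $\Lambda$ carries no transverse invariant measure. Then, it carries a unique harmonic measure, the Lyapunov exponent of this measure is negative, and $\Lambda$ has hyperbolic holonomy.
\end{thm}

The proof only involves a neighbourhood of $\Lambda$, so that singularities elsewhere are harmless (see also~\cite[Section~8]{DD}). Our main result is the following.

\begin{thm}\label{mainthm}
Let $\Lambda$ be an exceptional minimal set of a holomorphic foliation $\fol$ on a complex surface. Suppose that $\Lambda$ has hyperbolic holonomy, which is the case if it carries no transverse invariant measure. Suppose also that some leaf of $\Lambda$ is simply connected. Then, at least one of the following holds.
\begin{enumerate}
\item The foliation $\fol$ is transversely projective near $\Lambda$.
\item The set $\Lambda$ is a real analytic Levi-flat hypersurface and its holonomy is not discrete.
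\end{enumerate}
\end{thm}

The surface need not be compact. In fact, the same proof applies to any smooth transversely holomorphic foliation of a $4$-manifold by surfaces. The hypersurface in~(2) is then transversely real analytic. In the algebraic case, we obtain a global conclusion.

\begin{cor}\label{maincor}
Let $\fol$ be a singular holomorphic foliation on a projective surface. Let $\Lambda$ be an exceptional minimal set without transverse invariant measure, containing a simply connected leaf. Then, either $\Lambda$ is a real analytic Levi-flat hypersurface, or $\fol$ is the pull-back of a Riccati foliation on a ruled surface by a dominant rational map.
\end{cor}

Nothing is assumed on the singularities or on the normal bundle. Note that $\Lambda$ has uncountably many leaves and that only countably many have non-trivial holonomy. Hence, our topological hypothesis holds as soon as $\fol$ has no \emph{identity cycle}, that is, no loop with trivial holonomy which is essential in its leaf. It is satisfied by suspensions of quasi-Fuchsian groups, and also of singly degenerate surface groups, which are not expanding on their limit sets. The absence of singularities in $\Lambda$ is essential, as the Jouanolou foliation shows~\cite{AD}.

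Our results do not classify all exceptional minimal sets. They leave aside the Levi-flat hypersurfaces with non-discrete holonomy, and the minimal sets that have no simply connected leaf.

The closest earlier results are in real codimension one. Ghys~\cite{Ghy} constructs transverse projective structures for smooth Anosov foliations, and Deroin~\cite[Proposition~10.1]{Der} does so for expanding locally discrete groups of analytic circle diffeomorphisms. Duminy's theorem~\cite{CC} finds leaves with infinitely many ends in exceptional minimal sets. Filimonov and Kleptsyn~\cite{FK}, and then Alvarez et al.~\cite[Section~5]{Aetal}, relate the two phenomena. They observe that when squares of derivatives are summable along an orbit, the Schwarzian cocycle has a limit at each end. We borrow this idea. On complex surfaces, Deroin and Dupont~\cite{DD} use the entropy of harmonic measures to constrain minimal sets. Transverse structures near such sets are extended or excluded in~\cite{CG,ABB}, where their existence is an assumption.

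The proof goes as follows. If the holonomy is not discrete, we use the local flows of Nakai~\cite{Nak} and Loray--Rebelo~\cite{LR}, as in~\cite[Lemma~8.5]{DD}. The main case is the discrete one. On a simply connected leaf $L$, let $\theta$ be the modulus of the derivative of the holonomy from a base point and $s$ be its Schwarzian derivative. Then, $|ds|\leq C\theta^2$. We multiply lengths in $L$ by $\theta$, and discreteness implies that the balls of this new metric have finite area. If $\fol$ is not transversely projective, then $s$ has different limits along different contracting rays. Under an expansion hypothesis, one would join two such rays near infinity by a path along which $s$ hardly varies, and get a contradiction. In general, we know of no way to control the holonomy along such a path.

Instead, we count. Near every point of $L$, there is a small tripod along the three legs of which $s$ has three different limits. Since $L$ is a plane, the counting argument of Burton and Keane in percolation~\cite{BK} turns many disjoint tripods into as many disjoint sectors. In each sector, level lines of the real or imaginary part of $s$ have to travel a definite distance, and this costs area. Using the resulting inequality twice, we find that a ball contains $O(\log^2t)$ plaques on which $\theta\geq t$. On the other hand, two contractions already produce a power of $1/t$ such plaques.

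In Section~\ref{secholo}, we deal with non-discrete holonomy and reduce Theorem~\ref{mainthm} to this counting estimate, which is Proposition~\ref{propcount}. Section~\ref{secproof} contains its proof. In Section~\ref{secproj}, we deduce Corollary~\ref{maincor}.

\subsection*{Notation} The Schwarzian derivative of a holomorphic map $g$ is $Sg=\frac{g'''}{g'}-\frac32\left(\frac{g''}{g'}\right)^2$. It vanishes identically if and only if $g$ is a M\"obius transformation, and
\begin{equation}\label{cocycle}
S(g\circ h)=(Sg\circ h)\,(h')^2+Sh.
\end{equation}
Leafwise paths are piecewise smooth. The letters $C,C',c$ stand for positive constants, the values of which may vary. We write $C_R$ for a constant that also depends on $R$.

\section{Holonomy along a minimal set}\label{secholo}

From now on, $\Lambda$ is an exceptional minimal set with hyperbolic holonomy. Its trace on a transversal has empty interior and no isolated point. This trace and its complement are preserved by holonomy maps.

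\subsection{Transverse charts and distortion}

Fix a Hermitian metric on $M$ and one on the normal bundle $N$ of $\fol$. Cover $\Lambda$ by finitely many flow boxes $U_i$, each relatively compact in a larger one. Let $z_i\colon U_i\to T_i$ be the projection along the plaques, where $T_i\subset\C$ is a disk. We rescale the metric so that the plaques have diameter less than $1$. Let $(\chi_i)$ be a smooth partition of unity near $\Lambda$, with $\chi_i$ compactly supported in $U_i$. For $y\in\Lambda$, choose $i(y)$ with $\chi_{i(y)}(y)>0$ and set
\[z_y=\sum_i\chi_i(y)\,(d_yz_i)^{-1}\left(z_i-z_i(y)\right),\]
where $d_yz_i$ is seen as an isomorphism $N_y\to\C$. This is a holomorphic first integral near $y$, with values in $N_y$, which depends smoothly on $y$. For $r$ small independently of $y$, it identifies a transversal through $y$ with the disk $D_y(r)$ of center $0$ and radius $r$ in $N_y$.

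For a leafwise path $\gamma$ in $\Lambda$ from $x$ to $y$, let $h_\gamma\colon(N_x,0)\to(N_y,0)$ be its holonomy in these charts. Let also $f_\gamma=z_{i(y)}\circ z_y^{-1}\circ h_\gamma$, which takes values in $T_{i(y)}$. Note that $|f_\gamma'(0)|$ and $|h_\gamma'(0)|$ are comparable. If $\gamma$ is parametrized by arc length on $[0,T]$, define its \emph{weighted length} as
\[\ell(\gamma)=\int_0^T\left|h'_{\gamma|_{[0,t]}}(0)\right|dt.\]
We will use the classical control of distortion in the following form.

\begin{lem}\label{lemdist}
For every $R\geq1$, there exists $r(R)>0$ with the following property. If $\gamma$ starts at $x\in\Lambda$ and $\ell(\gamma)\leq R$, then $h_\gamma$ and $f_\gamma$ extend to holonomy maps on $D_x(r(R))$. Moreover, if $g$ is one of these two maps, then $|g'/g'(0)-1|\leq\frac1{10}$ on this disk.
\end{lem}

\begin{proof}
By compactness, the holonomies of paths of length at most $1$ in $\Lambda$ are defined on disks of a fixed radius $r_0$, with bounded derivatives up to order three and first derivative bounded from below. Cut $\gamma$ into pieces of length $1$, the last one being possibly shorter. Let $h_k$ be the holonomy of the first $k$ pieces and $\theta_k=|h_k'(0)|$. Since the derivative changes by a bounded factor along a piece, $\sum_k\theta_k\leq CR$. Suppose that $h_0,\dots,h_k$ are defined on $D_x(r)$ and satisfy the estimate. Then, $|h_j|\leq2\theta_jr$ for $j\leq k$. If $Rr$ is small, $h_{k+1}$ is therefore defined on $D_x(r)$ and
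\[\left|\log\frac{h'_{k+1}}{h'_{k+1}(0)}\right|\leq C\sum_{j\leq k}\theta_jr\leq C'Rr.\]
We conclude by induction. For $f_\gamma$, we treat the change of chart as one more piece.
\end{proof}

\subsection{Non-discrete holonomy}

By minimality, a projective structure can be detected on a single transversal.

\begin{lem}\label{lemcrit}
Let $\Omega$ be a transverse domain meeting $\Lambda$, with a holomorphic coordinate $w$. Suppose that the holonomy of every leafwise path in $\Lambda$ from $\Omega$ to $\Omega$ is a M\"obius transformation in this coordinate. Then, $\fol$ is transversely projective near $\Lambda$.
\end{lem}

\begin{proof}
Every $x\in\Lambda$ is joined to $\Omega$ by a leafwise path. Transporting $w$ along it, we get a first integral near $x$. Two such first integrals differ by a M\"obius transformation near each point of $\Lambda$ where both are defined. We thus have a section over the compact set $\Lambda$ of the sheaf of transverse projective structures. Such a section extends to a neighbourhood.
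\end{proof}

We now fix $p\in\Lambda$ on a loop with contracting hyperbolic holonomy $\varphi$. We take for $\Omega$ a small transversal through $p$, identified with $\{|w|<1\}$ in such a way that $\varphi(w)=\lambda w$, with $0<|\lambda|<1$. The points $w$ and $\lambda w$ are joined by leafwise paths of bounded length. Let $K=\Lambda\cap\Omega$. The next lemma is essentially known~\cite{Nak,LR,DD}. We include the short proof.

\begin{lem}\label{lemnondisc}
Suppose that the holonomy of $\Lambda$ is not discrete. Then, $K$ contains an arc. Moreover, either $\Lambda$ is a real analytic hypersurface, or $\fol$ is transversely projective near $\Lambda$.
\end{lem}

\begin{proof}
Since the leaf of $p$ is dense in $\Lambda$, there are holonomy maps $g_n\neq\id$ converging to the identity near some disk $\{|w|\leq\rho_0\}$ of $\Omega$. We claim that there are holonomy maps $k_n$ and positive numbers $\eps_n\to0$ such that $(k_n-\id)/\eps_n$ converges near $0$ to a function $V\not\equiv0$. We freely extract subsequences.

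Suppose first that $g_n(0)\neq0$ for all $n$. Let $m_n(\rho)=\max_{|w|\leq\rho}|g_n(w)-w|$ and define $\eps_n$ by $m_n(\rho_0)=\eps_n^2\rho_0$. Let $\rho_n$ be the largest $\rho\leq\rho_0$ such that $m_n(\rho)=\eps_n\rho$. Then, $\rho_n\leq\eps_n\rho_0$ and $m_n(\rho)\leq\eps_n\rho$ for $\rho\in[\rho_n,\rho_0]$. Choose $j=j_n$ with $|\lambda|/2\leq\rho_n|\lambda|^{-j}<1/2$ and let $k_n(w)=\lambda^{-j}g_n(\lambda^jw)$. We have $|k_n-\id|\leq\eps_n$ on $\Omega$, and $|k_n-\id|\geq\eps_n|\lambda|/2$ at some point of modulus at most $1/2$. The claim follows from Montel's theorem.

Suppose next that $g_n(0)=0$ for all $n$. If the $g_n$ are linear, take $k_n=g_n$. Otherwise, one of them does not commute with $\varphi$, and the commutator is a germ $k(w)=w+aw^j+\cdots$ with $a\neq0$ and $j\geq2$. Then, take $k_n(w)=\lambda^{-n}k(\lambda^nw)$. This proves the claim.

For small $t\in\mathbb{R}$, the iterates $k_n^{\lfloor t/\eps_n\rfloor}$ converge to the time $t$ of the flow of $V\partial_w$. Hence, this real flow preserves $K$. Straighten it near a point of $K$ where $V\neq0$. In the new holomorphic coordinate, $K$ is the product of a horizontal interval by a set $K'\subset\mathbb{R}$ with empty interior. If $K'$ has an isolated point, then $\Lambda$ is a real analytic hypersurface near one of its points, hence everywhere by minimality. Otherwise, let $g$ be a holonomy germ between two points of $K$ in this chart. It sends horizontal segments of $K$ to horizontal segments. So the imaginary part of $g'$ vanishes on a non-isolated family of segments, and $g$ is affine. We conclude by Lemma~\ref{lemcrit}.
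\end{proof}

\subsection{A weighted metric on a simply connected leaf}

Let $L\subset\Lambda$ be a simply connected leaf. It is not compact, so it is a plane. Fix $o\in L$ and identify $N_o$ isometrically with $\C$. The germs $h_\gamma$ and $f_\gamma$ of a path from $o$ to $y$ only depend on $y$, and we denote them by $h_y$ and $f_y$. Define
\[\theta(y)=|h_y'(0)|,\qquad s(y)=Sh_y(0),\qquad y\in L.\]
These are smooth functions on $L$. By the chain rule and~\eqref{cocycle},
\begin{equation}\label{gradients}
|d\theta|\leq C\theta,\qquad|ds|\leq C\theta^2.
\end{equation}
We call \emph{$\theta$-length} of a path of $L$ the integral of $\theta$ along it. If the path $\gamma$ starts at $y$, this is $\theta(y)\ell(\gamma)$. Let $\delta(y)$ be the infimum of the $\theta$-lengths of the paths from $o$ to $y$. By~\eqref{gradients}, the variation of $\theta$ along a path is at most $C$ times its $\theta$-length. In particular, $\theta\leq1+C\delta$.

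Fix a maximal $1$-separated subset $Y$ of $L$, for the metric induced by $M$. Distinct points of $Y$ never lie in the same plaque. For $y\in Y$, let $Q_y$ be the closed ball of center $y$ and radius $1$ in $L$. We call it a \emph{cell}. The cells are compact, connected, and cover $L$. On $Q_y$, the function $\theta$ is comparable to $\theta(y)$, and
\begin{equation}\label{osc}
\operatorname{diam}\delta(Q_y)\leq C\theta(y),\qquad\operatorname{diam}s(Q_y)\leq C\theta(y)^2.
\end{equation}
Finally, let $Y(R)=\{y\in Y;\ \delta(y)<R\}$. For every $R$, there exists $R'$ such that all the cells meeting $\{\delta\leq R\}$ are centered in $Y(R')$.

\begin{lem}\label{lemlower}
There exist $R,\alpha>0$ such that $\#\{y\in Y(R);\ \theta(y)\geq t\}\geq t^{-\alpha}$ for all small $t>0$.
\end{lem}

\begin{proof}
Let $\Omega'=\{|w|\leq1/2\}$. There is a holonomy germ $e$ at $0$ with $0<|e(0)|<1/2$. For $m$ large, the maps $\varphi^m$ and $e\circ\varphi^m$ send $\Omega'$ into itself, have disjoint images, and their derivatives have modulus in $[a,1/2]$ for some $a>0$. Fix $q\in L\cap\Omega'$. The words of length $k$ in these two maps send $q$ to $2^k$ distinct points of $L\cap\Omega'$. Each of them is joined to $q$ by $k$ paths of bounded length, and $\theta\leq C2^{-j}$ along the $j$-th one. So $\delta\leq C$ and $\theta\geq ca^k$ at these points. A cell contains a bounded number of points of $\Omega'$, and the lemma follows.
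\end{proof}

In view of Lemmas~\ref{lemnondisc} and~\ref{lemlower}, Theorem~\ref{mainthm} is a consequence of the following estimate.

\begin{prop}\label{propcount}
Suppose that the holonomy of $\Lambda$ is discrete and that $\fol$ is not transversely projective near $\Lambda$. Then, for every $R\geq1$ and $t\in(0,1/2]$,
\[\#\{y\in Y(R);\ \theta(y)\geq t\}\leq C_R\log^2t.\]
\end{prop}

\section{Proof of Proposition~\ref{propcount}}\label{secproof}

\subsection{Reduction to two lemmas}

In this section, the holonomy of $\Lambda$ is discrete. Set
\[n(R,t)=\#\{y\in Y(R);\ t\leq\theta(y)<2t\}.\]

\begin{lem}\label{lemarea}
For every $R\geq1$, we have $\sum_{y\in Y(R)}\theta(y)^2<+\infty$.
\end{lem}

\begin{lem}\label{lemkey}
Suppose that $\fol$ is not transversely projective near $\Lambda$. For every $R\geq1$, there exists $R'$ such that for all small $t>0$,
\[n(R,t)\,t^2\leq C\sum_{y\in Y(R')}\theta(y)\min\left(\theta(y)^2,t^2\right).\]
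\end{lem}

\begin{proof}[Proof of Proposition~\ref{propcount}, assuming these lemmas]
Since $\theta\min(\theta^2,t^2)\leq t\theta^2$, the two lemmas give
\begin{equation}\label{firstbound}
n(R,t)\leq C_R\,t^{-1}
\end{equation}
for all $R$ and all small $t$. By Lemma~\ref{lemarea}, this remains true for every $t>0$. Now, apply~\eqref{firstbound} with $R'$ instead of $R$ to the right hand side of Lemma~\ref{lemkey}. Split the sum according to the integer $k$ such that $2^kt\leq\theta(y)<2^{k+1}t$. Each $k\geq0$ contributes at most $C_Rt^2$. Since $\theta$ is bounded on $Y(R')$, there are $O(|\log t|)$ such contributions. Each $k<0$ contributes at most $C_R4^kt^2$. Hence, $n(R,t)\leq C_R|\log t|$ for $t$ small. Summing over dyadic values of $t$ gives the result.
\end{proof}

\subsection{Tripods in the plane}

We need two facts of plane topology. A \emph{tripod} is a closed subset of $L$ homeomorphic to the union of three half-lines with a common origin. These are its \emph{legs}. In the sphere $L\cup\{\infty\}$, they become three arcs with the same endpoints. By the Jordan--Schoenflies theorem, the complement of a tripod has three components, which we call its \emph{sectors}. The closure in $L$ of a sector is homeomorphic to a closed half-plane, the boundary of which consists of two legs.

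The first fact is the counting argument of Burton and Keane~\cite{BK}.

\begin{lem}\label{lemBK}
Among the sectors of $n$ pairwise disjoint tripods, there are $n$ which are pairwise disjoint.
\end{lem}

\begin{proof}
Fix a point outside the tripods, and call a sector \emph{outer} if it does not contain this point. There are $2n$ outer sectors. Let $\tau,\tau'$ be two of the tripods. Then, $\tau'$ lies in a sector $\Sigma$ of $\tau$, and $\tau$ lies in a sector $\Sigma'$ of $\tau'$. By connectedness, the other two sectors of $\tau'$ lie in $\Sigma$, and the other two sectors of $\tau$ lie in $\Sigma'$. In particular, $\Sigma$ and $\Sigma'$ are not both outer. If neither is, the four outer sectors of $\tau$ and $\tau'$ are disjoint. If $\Sigma$ is outer, it contains both outer sectors of $\tau'$, and symmetrically.

Thus, the outer sectors form a forest for inclusion, in which every non-minimal element has at least two children. So at least half of them are minimal, and these are pairwise disjoint.
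\end{proof}

\begin{lem}\label{lemlevel}
Let $H$ be a closed half-plane and $u\colon H\to\mathbb{R}$ be continuous. Suppose that $u$ has limits $a<b$ at the two ends of $\partial H$. Then, for every $v\in(a,b)$, the level set $\{u=v\}$ has a non-compact component which meets $\partial H$.
\end{lem}

\begin{proof}
Let $Z=\{u=v\}$. The set $Z\cap\partial H$ is compact. Suppose that all the components of $Z$ meeting $\partial H$ are compact. Since $Z$ is locally compact, each of them has a compact open neighbourhood in $Z$. We can thus write $Z$ as a disjoint union of a compact set $Z_1$ and of a closed set $Z_2$ which does not meet $\partial H$. Take two points of $\partial H$, one far towards each end. They are not separated by $Z_1$, which is compact, nor by $Z_2$. As $H$ is simply connected, the Mayer--Vietoris sequence shows that they are not separated by $Z_1\cup Z_2$. This is absurd, since $u<v$ at one of them and $u>v$ at the other.
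\end{proof}

\subsection{Geometric preparation}

We begin with two consequences of discreteness.

\begin{lem}\label{lemfinite}
Given small $r,a>0$, there exists $m$ such that for all $x\in\Lambda$ and all $i$, there are at most $m$ holonomy maps $f\colon D_x(r)\to T_i$ with $|f'(0)|\geq a$.
\end{lem}

\begin{proof}
Otherwise, there are $i$ and points $x_n$ converging to some $x\in\Lambda$, with at least $n$ such maps at $x_n$. Reading them in the chart $z_x$, we get infinitely many holonomy maps $f\colon D_x(r/2)\to T_i$ with $\sup_{D_x(r/4)}|f'|\geq a/2$. By the theorems of Montel and Hurwitz, some sequence $(f_n)$ of distinct such maps converges to a univalent map. For $n$ large, $f_{n+1}^{-1}\circ f_n$ is defined on $D_x(r/4)$. These maps differ from the identity and converge to it, which contradicts discreteness.
\end{proof}

\begin{lem}\label{lemoverlap}
Let $R\geq1$ and $r=r(R)$. Let $\Delta\subset D_o(r/100)$ be a closed disk which does not meet $\Lambda$. Then, the sets $f_y(\Delta)$, for $y\in Y(R)$, have bounded overlap in the disjoint union of the $T_i$.
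\end{lem}

\begin{proof}
By Lemma~\ref{lemdist}, $f_y$ is defined on $D_o(r)$, where it multiplies distances by factors between $0.9a_y$ and $1.1a_y$, with $a_y=|f_y'(0)|$. Let $\eta>0$ be the distance from $\Delta$ to the trace of $\Lambda$. For $z\in\Delta$, the distance from $f_y(z)$ to the trace of $\Lambda$ lies between $0.9\,a_y\eta$ and $a_yr$.

Consider finitely many $y\in Y(R)$, with the same $i(y)=i$, such that the sets $f_y(\Delta)$ have a common point. By the above, the ratios of the $a_y$ are bounded in terms of $r$ and $\eta$ only. Let $y_0$ be one of these points for which $a_y$ is maximal. Then,
\[f_y(D_o(r/10))\subset\left\{|z-f_{y_0}(0)|<a_{y_0}r/5\right\}\subset f_{y_0}(D_o(r/2)).\]
So the holonomy maps $f_o\circ f_{y_0}^{-1}\circ f_y$ are defined on $D_o(r/10)$, and their derivatives at $0$ are bounded from below. They are pairwise distinct, since the points $f_y(0)=z_i(y)$ are. Lemma~\ref{lemfinite} bounds their number.
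\end{proof}

\begin{proof}[Proof of Lemma~\ref{lemarea}]
A disk $\Delta$ as above exists because $\Lambda$ has empty interior. The area of $f_y(\Delta)$ is comparable to $\theta(y)^2$, and the $T_i$ have finite area.
\end{proof}

Next, we see how the lack of a projective structure produces tripods everywhere in $L$.

\begin{lem}\label{lemtripod}
Suppose that $\fol$ is not transversely projective near $\Lambda$. There exists $C_1>0$ such that for every $y\in L$, there is a tripod $\tau_y$ with the following properties.
\begin{enumerate}
\item Every point of $\tau_y$ is joined to $y$ by a path of $\theta$-length at most $C_1\theta(y)$.
\item The function $s$ has a limit along each leg of $\tau_y$, and the three limits are at mutual distance at least $C_1^{-1}\theta(y)^2$.
\end{enumerate}
\end{lem}

\begin{proof}
We compute Schwarzian derivatives in the coordinate $w$ of $\Omega$. By Lemma~\ref{lemcrit}, some holonomy germ $g$ between two points of $K$ is not a M\"obius transformation. Since $K$ has no isolated point, we can suppose that $g$ is defined near a point $q\in K$ with $Sg(q)\neq0$. Choose a holonomy germ $e$ at $0$ with $e(0)$ close to $q$, and let $k=e\circ\varphi^m$. For $m$ large, \eqref{cocycle} gives
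\[0<\left|S(g\circ k)(q)-Sk(q)\right|=\left|Sg(k(q))\right||k'(q)|^2<|Sg(q)|.\]
Hence, the Schwarzian derivatives at $q$ of $\id$, $g$, $k$ and $g\circ k$ take at least three values. We thus get a disk $O\subset\Omega$ centered at $q$ and three holonomy maps $k_1,k_2,k_3\colon O\to\Omega$, given by paths of bounded length, such that $|Sk_i-Sk_j|\geq c$ on $O$ for $i\neq j$.

By minimality and compactness, every $y\in L$ is joined to a point $q'\in O$ by a leafwise path of bounded length. Let $h$ be the holonomy germ from $o$ to $q'$, with values in the coordinate $w$. Then, $|h'(0)|$ is comparable to $\theta(y)$. Let $\gamma_j$ be the ray which goes from $y$ to $q'$, then to $k_j(q')$, and then successively to $\lambda k_j(q')$, $\lambda^2k_j(q')$, and so on. The function $\theta$ decays geometrically along $\gamma_j$. So this ray is proper and has $\theta$-length at most $C\theta(y)$. By~\eqref{gradients}, $s$ has a limit along it. Since $\varphi$ is linear and the changes of charts have bounded Schwarzian derivatives, this limit is
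\[S(k_j\circ h)(0)=Sk_j(q')\,h'(0)^2+Sh(0).\]
The three limits are therefore at mutual distance at least $c\,\theta(y)^2$.

It remains to extract a tripod. In the sphere $L\cup\{\infty\}$, each $\gamma_j\cup\{\infty\}$ contains an arc $A_j$ from $y$ to $\infty$. As the limits of $s$ are distinct, these arcs are disjoint in a punctured neighbourhood of $\infty$. Let $x$ be the last point of $A_2\cap L$ on $A_1$. The parts of $A_1$ and $A_2$ beyond $x$ form a Jordan curve $J$. The union of $A_3$ and of the part of $A_1$ before $x$ contains an arc from $\infty$ to $x$. We stop it when it first meets $J\cap L$. Adding it to $J$ and removing $\infty$, we obtain $\tau_y$.
\end{proof}

\subsection{End of the proof}

\begin{proof}[Proof of Lemma~\ref{lemkey}]
Consider the $n(R,t)$ points $y\in Y(R)$ with $t\leq\theta(y)<2t$, and their tripods. If $\tau_y$ meets $\tau_{y'}$, there is a path $\gamma$ from $y$ to $y'$ with $\ell(\gamma)\leq4C_1$ and $|h'_\gamma(0)|\geq1/2$. By Lemma~\ref{lemdist}, $f_\gamma$ is defined on a disk $D_y(r)$ of fixed radius. Moreover, $y'$ is determined by $i(y')$ and $f_\gamma(0)$. By Lemma~\ref{lemfinite}, each of our tripods meets a bounded number of the others. So we can select $n\geq c\,n(R,t)$ of them which are pairwise disjoint. Let $\Sigma_1,\dots,\Sigma_n$ be disjoint sectors given by Lemma~\ref{lemBK}.

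On the selected tripods, $\theta\leq Ct$ and $\delta\leq R+Ct$. By~\eqref{osc}, if $t$ is small, all the cells that meet one of them lie in $\{\delta<R+1\}$. Choose $R'$ such that the cells meeting $\{\delta\leq R+2\}$ are centered in $Y(R')$. Let $Y_j$ be the set of $y\in Y(R')$ such that $Q_y\subset\Sigma_j$. These sets are pairwise disjoint. It is therefore enough to prove that
\begin{equation}\label{onesector}
t^2\leq C\sum_{y\in Y_j}\theta(y)\min\left(\theta(y)^2,t^2\right),\qquad j=1,\dots,n.
\end{equation}

Fix $j$. By Lemma~\ref{lemtripod}, we can choose $u$ among the real and imaginary parts of $s$, so that its limits at the two ends of $\partial\Sigma_j$ differ by at least $ct^2$. Let $I$ be an open interval of length $ct^2$ between these limits. By~\eqref{osc} and Lemma~\ref{lemarea}, the lengths of the intervals $u(Q_y)$, for $y\in Y(R')$, have a finite sum. So almost every $v\in I$ belongs to finitely many of them only. Fix such a $v$.

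By Lemma~\ref{lemlevel}, $\{u=v\}\cap\overline{\Sigma}_j$ contains a closed, connected and non-compact set $W$ which meets $\partial\Sigma_j$. The set $W$ meets infinitely many cells, but only finitely many that are centered in $Y(R')$. Hence, it is not contained in $\{\delta\leq R+2\}$. Since it is connected, $\delta(W)$ contains $[R+1,R+2]$. A cell containing a point of $W$ where $\delta\in[R+1,R+2]$ meets none of the selected tripods. It is thus contained in $\Sigma_j$, and its center belongs to $Y_j$. The images by $\delta$ of these cells cover an interval of length~$1$. By~\eqref{osc},
\[1\leq C\sum_{y\in Y_j}\theta(y)\,\mathbf{1}_{u(Q_y)}(v).\]
Integrate this inequality over $v\in I$. The length of $u(Q_y)\cap I$ is at most $C\min(\theta(y)^2,t^2)$, and we get~\eqref{onesector}.
\end{proof}

This completes the proof of Proposition~\ref{propcount} and of Theorem~\ref{mainthm}.

\section{Foliations on projective surfaces}\label{secproj}

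In this section, $M$ is projective and $\Lambda$ satisfies the hypotheses of Corollary~\ref{maincor}. By Theorem~\ref{thmDK}, it has hyperbolic holonomy.

\subsection{Algebraicity of the projective structure}

We use a theorem of Andreotti~\cite{And}. Let $W$ be a connected complex surface containing a non-empty relatively compact open set $U$. Suppose that each point of $\partial U$ lies on the smooth, strictly pseudoconcave boundary of a local domain contained in $U$. Then, $W$ is pseudoconcave in his sense, and its field of meromorphic functions has transcendence degree at most~$2$. The following is a weak form of the convexity results of~\cite{Bru,CG,DDK}.

\begin{lem}\label{lemconcave}
Every connected neighbourhood $W$ of $\Lambda$ contains such an open set $U$.
\end{lem}

\begin{proof}
In a flow box with coordinates $(\zeta,z)$ and plaques $\{z=\mathrm{const}\}$, write the norm of $\partial_z$ in $N$ as $e^{-\chi}$. The leafwise Laplacian $\Delta\chi$ does not depend on the flow box. The Lyapunov exponent of a harmonic measure $\mu$ is $-\int\Delta\chi\,d\mu$, see~\cite{Can}. By Theorem~\ref{thmDK}, $\int\Delta\chi\,d\mu>0$ for the only probability measure $\mu$ on $\Lambda$ which annihilates the leafwise Laplacians of smooth functions. By the Hahn--Banach theorem, there is a smooth function $\psi$ with $\Delta(\chi+\psi)>0$ on $\Lambda$. Changing the metric of $N$, we can assume that $\chi$ is strictly subharmonic along the leaves of $\Lambda$.

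For $y\in\Lambda$, let $P_y$ be a small geodesic disk orthogonal to the leaf at $y$. Let $U$ be the union of the sets $P_y\cap\{|z_y|<\eps\}$. It is a union of open tubes around plaques, and is relatively compact in $W$ for $\eps$ small. By compactness of $\Lambda$, each point of $\partial U$ lies on the lateral boundary of one of these tubes. Take coordinates in which the corresponding plaque is $\{z=0\}$. The tube is defined by $F<\eps^2$, where $F=e^{-2\chi(\zeta,0)}|z|^2+O(|z|^3)$ is smooth, with uniform bounds. After the dilation $z=\eps z'$, its boundary converges in the $C^2$ topology, uniformly as $\eps\to0$, to the boundary of $\{\log|z'|<\chi(\zeta,0)\}$. This domain is strictly pseudoconcave, and so is the tube for $\eps$ small.
\end{proof}

Following~\cite{LPT}, we say that $\fol$ is \emph{transversely projective on $M$} if there is a flat rational $\mathfrak{sl}_2$-connection on $M\times\C^2$, an off-diagonal entry of which is a $1$-form defining $\fol$.

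\begin{lem}\label{lemrational}
If $\fol$ is transversely projective near $\Lambda$, then it is transversely projective on $M$.
\end{lem}

\begin{proof}
Choose algebraically independent rational functions $x,y$ on $M$, with $x$ not constant on the leaves. Then, $\fol$ is defined by $dy-a\,dx$, for a rational function $a$. Let $q$ be the Schwarzian derivative, with respect to $\partial_y$, of the projective first integrals. It is a meromorphic function on a connected neighbourhood of $\Lambda$. A first integral $\phi$ satisfies $\phi_x=-a\phi_y$. Differentiating this relation, we get
\begin{equation}\label{eqq}
q_x+aq_y+2a_yq+a_{yyy}=0.
\end{equation}
By Lemma~\ref{lemconcave} and Andreotti's theorem, $q$ is algebraic over $\C(M)$. The trace of a finite extension commutes with $\partial_x$ and $\partial_y$. Hence, the average $q_0$ of the conjugates of $q$ is a rational solution of~\eqref{eqq}. This equation is the integrability condition of the system
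\[\psi_{yy}=-\tfrac12q_0\psi,\qquad\psi_x=-a\psi_y+\tfrac12a_y\psi.\]
In the unknowns $(\psi_y,\psi)$, the system is a flat rational $\mathfrak{sl}_2$-connection. It has the required form, since $d\psi=(dy-a\,dx)\psi_y+\frac12a_y\psi\,dx$.
\end{proof}

\subsection{Proof of Corollary~\ref{maincor}}

We need one more lemma, in the spirit of Duminy's theorem.

\begin{lem}\label{lemreal}
If the trace of $\Lambda$ on a transversal is contained in a real analytic arc near one of its points, then $\Lambda$ is a real analytic hypersurface.
\end{lem}

\begin{proof}
By minimality, the assumption holds near every point of $\Lambda$, and the conclusion holds as soon as a trace contains an arc. Suppose that this is not so. Then, the holonomy is discrete by Lemma~\ref{lemnondisc}. We claim that
\begin{equation}\label{sumtheta}
\sum_{y\in Y(R)}\theta(y)<+\infty,\qquad R\geq1.
\end{equation}
Let $A\subset D_o(r(R)/100)$ be an analytic arc containing the trace of $\Lambda$ near $0$. In Lemma~\ref{lemoverlap}, we can take $\Delta$ centered on $A$. Cover the compact sets $z_i(\Lambda\cap\operatorname{supp}\chi_i)$ by finitely many holomorphic charts in which $\Lambda$ lies in a real segment. By Lemma~\ref{lemarea}, $f_y(A)$ is contained in one of these charts for all but finitely many $y\in Y(R)$. By the identity principle, it is then contained in the real segment. The arcs $f_y(A\cap\Delta)$ have bounded overlap and lengths comparable to $\theta(y)$. This gives~\eqref{sumtheta}.

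By~\eqref{osc} and~\eqref{sumtheta}, almost every level set $\{\delta=\rho\}$ meets finitely many cells, and so is compact. By Lemma~\ref{lemlower}, $\{\delta<\rho\}$ is not relatively compact for $\rho$ large. Since $L$ has one end, it follows that $\delta$ is bounded. By Lemma~\ref{lemdist}, all the $h_y$, for $y\in L$, are then defined on a common disk, where $|h_y'|\leq C$. Take in this disk a point $q$ of the leaf of $p$, very close to $0$. Any leafwise path issued from $q$ can be followed, plaque by plaque, by a path of $L$ issued from $o$. Indeed, the transverse distance between the two paths is $|h_y(q)|\leq C|q|$ at each step. So the holonomies of the paths issued from $q$ have bounded derivatives. This is impossible, because the leaf of $p$ contains a hyperbolic loop.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{maincor}]
Suppose that $\Lambda$ is not a real analytic hypersurface. By Theorem~\ref{mainthm} and Lemma~\ref{lemrational}, $\fol$ is transversely projective on $M$. By a theorem of Loray, Pereira and Touzet~\cite[Theorem~D]{LPT}, one of the following holds.
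\begin{enumerate}
\item The pull-back of $\fol$ by a generically finite morphism is defined by a closed rational $1$-form.
\item The foliation $\fol$ is the pull-back of a Riccati foliation on a ruled surface by a dominant rational map.
\item The foliation $\fol$ is a rational pull-back of a tautological Riccati foliation over a polydisk Shimura modular orbifold.
\end{enumerate}
We exclude~(1) and~(3). The leaf of $p$ is not contained in an algebraic curve, because $\Lambda$ is not a compact leaf. So it meets any curve of $M$ in a discrete subset, and its hyperbolic loop can be moved off this curve.

In case~(1), some power of this loop lifts to a loop along which the morphism is \'etale and the closed form has neither zeros nor poles. The holonomy of such a loop is trivial, a contradiction.

In case~(3), the monodromy preserves a non-degenerate Hermitian form. So outside a curve, $\fol$ has submersive first integrals that differ by elements of $\mathrm{PSU}(2)$, or by elements of $\mathrm{PSU}(1,1)$. The hyperbolic loop excludes the first group. For the second one, it forces the leaf of $p$ to be sent to the unit circle. As this leaf is dense in $\Lambda$, the trace of $\Lambda$ is locally contained in a real analytic arc. Lemma~\ref{lemreal} gives a contradiction.
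\end{proof}

\end{document}
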